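\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\dd}{\mathrm{d}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Non-Flat Control Systems Which Become Flat\\ by Adding an Uncoupled Integrator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the cancellation problem for flatness has a negative answer. For every $m\geq5$ we construct a quadratic control-affine system with $m$ inputs which has no flat output of any order near any point, although its product with a single uncoupled integrator is flat.
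\end{abstract}

\noindent\textbf{Keywords:} Flatness, Stable flatness, Cancellation problem, Nonlinear control systems

\section{Introduction}

A control system
\[
\dot x=f(x,u)
\]
with $m$ inputs is flat if its trajectories correspond locally one-to-one to those of $m$ free functions, by formulas which involve only finitely many time derivatives in either direction (Fliess, L\'evine, Martin \& Rouchon, 1995, 1999a). Verifiable characterizations are available for particular classes. These include static feedback linearizable systems (Jakubczyk \& Respondek, 1980), single-input systems (Charlet, L\'evine \& Marino, 1989), driftless systems with two inputs (Martin \& Rouchon, 1994), and systems linearizable by a one-fold prolongation (Nicolau \& Respondek, 2017). Gst\"ottner, Kolar and Sch\"oberl (2023) characterized the two-input systems which admit a linearizing endogenous feedback of dimension at most two. First steps towards more inputs are taken in Hartl, Gst\"ottner and Sch\"oberl (2026). Each of these results restricts the system or the size of the feedback.

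A theory without such restrictions has to describe how flatness behaves under the basic operations on systems. The simplest one is the product, in which two systems run side by side without any coupling. A product of flat systems is flat. We study the converse, in the case which is most favourable to it:
\begin{quote}
\emph{If a system becomes flat when uncoupled integrators are placed next to it, was it flat already?}
\end{quote}
For static feedback linearizability the answer is yes, because the distributions of the classical test split over a product. For flatness, the question is the differential counterpart of Zariski's problem whether stably rational varieties are rational. That problem was answered negatively by Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer (1985). Their examples do not carry over, since every variety is generically trivial in the local analytic sense.

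The question is also a special case of a well-known one, namely whether subsystems of flat systems are flat, or whether non-endogenous feedback can linearize more systems than endogenous feedback, see Fliess, L\'evine, Martin and Rouchon (1999b) and Avanessoff and Pomet (2007). Affirmative answers to that question have been put forward, see Chetverikov (2004) and, for two inputs, Ollivier and Sadik (2017). A counterexample to cancellation has to do more than exhibit a non-flat subsystem of a flat system. The subsystem must be a direct factor with a trivial complement, so no obstruction which survives the addition of an integrator can be used to prove that it is not flat.

In this contribution we construct such counterexamples for all $m\geq5$. The smallest one has $27$ states. It is not flat on any open set, even if the flat output may depend on time and on arbitrarily many derivatives of the input. Its product with one integrator is flat on an open dense set. Hence flatness cannot be tested factor by factor, and no characterization of flatness can be insensitive to an uncoupled integrator. We do not decide the cancellation problem for $m\leq4$.

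The idea is as follows. Our systems are linear along certain moving lines. The direction of such a line is not free, but has to satisfy one differential equation. This equation is itself a flat single-input system, and the added integrator serves as its flat output. Conversely, a flat output of the system alone would select a solution of this equation as a function of the system variables, and we show that no such selection exists. Differentiating a parameterization with respect to the highest derivative of a free function goes back to Hilbert (1912) and is the basis of the ruled manifold criterion of Sluis (1993) and Rouchon (1994). Viewing an incidence correspondence as a bundle in two ways is a standard device in the study of stable rationality. We also use the canonical form of Silverman (1966) and a transcendence theorem of Ax (1971).

Sections \ref{se:notation} and \ref{se:prelim} contain notation and preliminaries. The systems are defined in Section \ref{se:systems}, the main results are stated in Section \ref{se:main}, and Section \ref{se:example} spells out the case $m=5$. The two theorems are proven in Sections \ref{se:proofA} and \ref{se:proofB}, and the lemmas in Appendix \ref{ap}.

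\section{Notation}\label{se:notation}

All variables are real. Subscripts denote components, and $u^{(k)}$ is the $k$-th time derivative of $u$. The jet manifold of a system has the coordinates $(t,x,u,\dot u,\ldots)$ and carries the total derivative
\[
D=\partial_t+f\cdot\partial_x+\dot u\cdot\partial_u+\ldots
\]
Functions on it are smooth and depend locally on finitely many coordinates, and basic open sets restrict finitely many coordinates. We write both $D\varphi$ and $\dot\varphi$. The integrator $\dot\xi=u_m$ is denoted by $T$. The product $\Sigma\times\Sigma'$ consists of the equations of $\Sigma$ and $\Sigma'$ in disjoint variables with a common time, and $T^k$ is the product of $k$ integrators.

\section{Preliminaries}\label{se:prelim}

\begin{definition}\label{def}
Open subsets of the jet manifolds of two systems are \emph{equivalent} if there are mutually inverse smooth maps between them which preserve $t$ and commute with $D$. A system with $m$ inputs is \emph{flat} on an open set if this set is locally equivalent to open subsets of $T^m$. The states of $T^m$ then form a \emph{flat output}. A system $\Sigma$ is \emph{stably flat} if $\Sigma\times T^k$ is flat for some $k$.
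\end{definition}

This is the usual local notion of flatness, with time-dependent flat outputs admitted.

On a product $\Sigma'\times T$, let $y$ be the state of the integrator and put $\partial_k=\partial/\partial y^{(k)}$, $\partial_{-1}=0$. These vector fields commute and satisfy $[\partial_k,D]=\partial_{k-1}$. We say that $\varphi$ has \emph{order at most} $k\geq-1$ if $\partial_i\varphi=0$ for all $i>k$. The commutation relation gives
\begin{equation}\label{eq:order}
\varphi\text{ has order at most }k\iff D\varphi\text{ has order at most }k+1,\quad\text{and then }\partial_{k+1}D\varphi=\partial_k\varphi .
\end{equation}

The following lemma is the canonical form of Silverman (1966), with coefficients generated by a flat system.

\begin{lemma}\label{lem:linear}
Extend a flat system, called the base, by
\[
\dot X=AX+b\,\upsilon+a,\qquad X\in\R^{\nu},
\]
where $\upsilon$ is a new scalar input, $A$ is constant, and $a,b$ are functions on the jet manifold of the base. Put $b_0=b$, $b_{k+1}=Ab_k-Db_k$ and $\Delta=\det(b_0,\ldots,b_{\nu-1})$. Where $\Delta\neq0$, the extended system is flat. A flat output consists of one of the base together with $\Lambda X$, where $\Lambda$ is the last row of $(b_0,\ldots,b_{\nu-1})^{-1}$.
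\end{lemma}

\begin{theorem}[Ax, 1971]\label{thm:ax}
Let $\phi_1,\ldots,\phi_k$, $k\geq1$, be germs of analytic functions of one variable which are linearly independent over $\mathbb{Q}$ modulo constants. Then the field generated by $\phi_1,\ldots,\phi_k,\exp\phi_1,\ldots,\exp\phi_k$ has transcendence degree at least $k+1$ over $\CC$.
\end{theorem}

\section{A Family of Quadratic Systems}\label{se:systems}

Let $m\geq5$ and $q=(q_0,\ldots,q_{m-1})\in\R^m$. Define the quadratic forms
\begin{gather*}
Q_1=\tfrac12(q_1^2+q_2^2-q_0^2),\qquad Q_2=\tfrac12(q_3^2+q_4^2-q_0^2),\\
Q_k=\tfrac12(q_{k+2}^2-kq_0^2-q_1^2),\qquad k=3,\ldots,m-3 .
\end{gather*}
The second line is empty for $m=5$. Let $B_k$ be the symmetric bilinear form with $B_k(q,q)=2Q_k(q)$, and put
\[
w(q)=(q,Q_1(q),\ldots,Q_{m-3}(q))\in\R^{2m-3}.
\]
We write points of $\R^{2m-3}$ as $(q,P)$. With $\ell_1(q)=q_1+2q_0$ and $\ell_2(q)=q_3+2q_0$, define the skew-symmetric form
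\[
\omega\big((q,P),(q',P')\big)=\sum_{a=1}^2\big(P_a\,\ell_a(q')-\ell_a(q)\,P_a'\big).
\]
Our system is
\begin{equation}\label{eq:sys}
\Sigma_m:\qquad \dot q=u,\qquad z^{(3)}=w(q),\qquad \dot\zeta=q_0^2+\omega(w,\dot w),
\end{equation}
where $\dot w=(u,B_1(q,u),\ldots,B_{m-3}(q,u))$. Its input is $u\in\R^m$ and its state is $(q,z,\dot z,\ddot z,\zeta)\in\R^{7m-8}$. It is control-affine, and its vector fields are polynomials of degree at most two.

We now describe the lines contained in the image of $w$. For $s=(s_1,s_2)\in\R^2$ and $a=1,2$, put $c_a=\cos s_a$, $\sigma_a=\sin s_a$ and $C_a=c_a+2$. Let
\[
e(s)=(1,c_1,\sigma_1,c_2,\sigma_2,e_5,\ldots,e_{m-1}),\qquad e_{k+2}=\pm\sqrt{k+c_1^2},
\]
with any fixed choice of signs. The components of $e$ are linearly independent functions, because the square roots have distinct complex branch points. Define
\[
p_k=B_k(q,e),\qquad v=(e,p),\qquad \bar q=q-q_0e,\qquad \bar w=w(\bar q),\qquad \tilde\zeta=\zeta-q_0\,\omega(\bar w,v),
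\]
and the one-forms $\eta_a=B_a(e,\dd q)$, that is,
\[
\eta_1=c_1\dd q_1+\sigma_1\dd q_2-\dd q_0,\qquad \eta_2=c_2\dd q_3+\sigma_2\dd q_4-\dd q_0 .
\]
Finally, define $g$, the row vector $\gamma$, $h$ and $J$ by
\begin{align*}
g(s,q)&=-q_2s_1-q_4s_2-q_0(c_1+c_2)-2(p_1+p_2),\\
\gamma(s)\cdot\dd q&=s_1\dd q_2+s_2\dd q_4+c_1(\dd q_0-\eta_1)+c_2(\dd q_0-\eta_2),\\
h(s,u)&=1+\gamma(s)\cdot u,\qquad\qquad J(s,q,u)=\det\partial_s(g,h).
\end{align*}

\begin{lemma}\label{lem:id}
\begin{enumerate}
\item[(a)] The nonzero common zeros of the $Q_k$ are the vectors $\mu\,e(s)$, $\mu\neq0$, for the various choices of signs. The common zero set contains no two-dimensional linear subspace.
\item[(b)] We have $w=\bar w+q_0v$. Along a trajectory of $\Sigma_m$ and for an arbitrary function $s(t)$,
\begin{equation}\label{eq:zeta}
\dot{\tilde\zeta}=\omega(\bar w,\dot{\bar w})+2q_0\,\omega(v,\dot{\bar w})+q_0^2\big(1+\omega(v,\dot v)\big).
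\end{equation}
\item[(c)] As one-forms in $(s,q)$,
\[
\omega(v,\dd v)=\sum_{a=1}^2(p_a\dd C_a-C_a\dd p_a)=\dd g+\gamma\cdot\dd q .
\]
\item[(d)] We have $\gamma\cdot e=c_1+c_2+s_1\sigma_1+s_2\sigma_2$. The function $J$ is a polynomial in $c_a,\sigma_a,q,u$ and does not vanish identically.
\end{enumerate}
\end{lemma}

By (b), the system is affine in the coordinate $q_0$ along the lines with direction $v$ exactly if
\begin{equation}\label{eq:dir}
1+\omega(v,\dot v)=0 .
\end{equation}
We call \eqref{eq:dir} the \emph{direction equation}. By (c), with $\kappa_a=p_a/C_a$, it has the two equivalent forms
\begin{gather}
\dot g+h=0,\label{eq:dirg}\\
C_1^2\dot\kappa_1+C_2^2\dot\kappa_2=1 .\label{eq:dirk}
\end{gather}

\section{Main Results}\label{se:main}

\begin{theorem}\label{thm:A}
Let $m\geq5$. No nonempty open subset of the jet manifold of $\Sigma_m$ is equivalent to an open subset of a product $\Sigma'\times T$. In particular, $\Sigma_m$ is not flat on any nonempty open set.
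\end{theorem}

\begin{theorem}\label{thm:B}
Let $m\geq5$. The system $\Sigma_m\times T$ is flat on an open dense subset of its jet manifold, with time-invariant analytic flat outputs.
\end{theorem}

Thus $\Sigma_m\times T$ is generically equivalent to $T^m\times T$, while $\Sigma_m$ is nowhere equivalent to $T^m$. One integrator is enough for any number of copies.

\begin{corollary}
Let $\Sigma'$ have at least one input and be flat on an open dense set. Then for all $m_1,\ldots,m_k\geq5$, the product $\Sigma_{m_1}\times\ldots\times\Sigma_{m_k}\times\Sigma'$ is flat on an open dense set, although none of the factors $\Sigma_{m_i}$ is flat anywhere.
\end{corollary}

\begin{proof}
Generically, $\Sigma'$ is equivalent to $T^{m'}$ with $m'\geq1$, and $\Sigma_{m_k}\times T^{m'}$ is equivalent to $T^{m_k+m'}$ by Theorem \ref{thm:B}. The claim follows by induction on $k$.
\end{proof}

\subsection{Computation of Flat Outputs}\label{se:comp}

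The proof of Theorem \ref{thm:B} is constructive. One first solves
\begin{equation}\label{eq:solve}
g(s,q)=\xi,\qquad h(s,u)=-u_m
\end{equation}
for $s$, at a point where $J\neq0$. With $\rho_1=c_1q_2-\sigma_1q_1$ and $\rho_2=c_2q_4-\sigma_2q_3$, a flat output of $\Sigma_m\times T$ is
\begin{equation}\label{eq:fo}
\big(\kappa_1,\ \kappa_2,\ s_2,\ \rho_1,\ \rho_2,\ p_3,\ldots,p_{m-3},\ \Lambda X\big).
\end{equation}
Here $X=(z,\dot z,\ddot z,\tilde\zeta)$, and $\Lambda$ is obtained by applying Lemma \ref{lem:linear} to the linear system \eqref{eq:fibre} below. Prescribing $\xi$ as a function of time imposes a differential equation on the functions \eqref{eq:fo}, so it does not yield a flat output of $\Sigma_m$.

\section{Example}\label{se:example}

For $m=5$, the system \eqref{eq:sys} has $27$ states and reads
\begin{align*}
\dot q_i&=u_i,\qquad z_i^{(3)}=q_i,\qquad i=0,\ldots,4,\\
z_5^{(3)}&=Q_1=\tfrac12(q_1^2+q_2^2-q_0^2),\qquad z_6^{(3)}=Q_2=\tfrac12(q_3^2+q_4^2-q_0^2),\\
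\dot\zeta&=q_0^2+Q_1(u_1+2u_0)-(q_1+2q_0)(q_1u_1+q_2u_2-q_0u_0)\\
&\phantom{{}=q_0^2}+Q_2(u_3+2u_0)-(q_3+2q_0)(q_3u_3+q_4u_4-q_0u_0).
\end{align*}
It is not flat. Now add the equation $\dot\xi=u_5$, which shares no variable with the others, and determine $s$ from \eqref{eq:solve}. The first five components of the flat output \eqref{eq:fo} are
\begin{gather*}
y_1=\frac{c_1q_1+\sigma_1q_2-q_0}{c_1+2},\qquad y_2=\frac{c_2q_3+\sigma_2q_4-q_0}{c_2+2},\qquad y_3=s_2,\\
y_4=c_1q_2-\sigma_1q_1,\qquad y_5=c_2q_4-\sigma_2q_3 .
\end{gather*}
The missing angle is recovered from \eqref{eq:dirk} as
\[
\cos s_1=-2+\sqrt{\frac{1-(2+\cos y_3)^2\,\dot y_2}{\dot y_1}} .
\]
So $y_1,\ldots,y_5$ determine the line $\bar q+\R e$ on which $q$ lies. The position $q_0$ on this line is the input of a controllable linear system with the $22$ states $X$, which supplies the sixth component $\Lambda X$. Finally, $\xi=g(s,q)$.

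\section{Proof of Theorem \ref{thm:A}}\label{se:proofA}

Assume that a nonempty open subset of the jet manifold of $\Sigma_m$ is equivalent to an open subset of $\Sigma'\times T$. The vector fields $\partial_k$ of Section \ref{se:prelim} then act on the functions of the coordinates
\begin{equation}\label{eq:coord}
t,\ z,\ \dot z,\ \ddot z,\ \zeta,\ q,\ q^{(1)}=u,\ q^{(2)},\ \ldots
\end{equation}
of $\Sigma_m$, and $\partial_kt=0$. The word ``order'' always refers to the $\partial_k$. We shrink the open set whenever this is convenient.

\subsection*{The Direction Equation Is Necessary}

Some $\partial_kz$ is not identically zero. Otherwise, by \eqref{eq:sys} and \eqref{eq:order}, all $\partial_k$ would annihilate all coordinates \eqref{eq:coord}, in contradiction to $\partial_0y=1$. Let $r$ be the largest index with $\partial_rz\not\equiv0$, restrict to an open set where $\partial_rz\neq0$, and put $N=r+3$. Then $w=D^3z$ has order at most $N$, and
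\[
\partial_Nw=\partial_rz\neq0,\qquad \partial_{N-1}w=3D\partial_rz+\partial_{r-1}z .
\]
These two expressions have orders at most $N-3$ and $N-2$, respectively. Hence
\begin{equation}\label{eq:affine}
\partial_N^2w=\partial_N\partial_{N-1}w=\partial_{N-1}^2w=0 .
\end{equation}
Put $a=\partial_Nq$ and $a'=\partial_{N-1}q$. Since $w$ is a function of $q$, we have $a\neq0$. Applying \eqref{eq:affine} to the components $q$ and $Q_k(q)$ of $w$ gives
\[
B_k(a,a)=B_k(a,a')=B_k(a',a')=0\qquad\text{for all }k .
\]
By Lemma \ref{lem:id}(a), we have $a=\mu\,e(s)$ with smooth functions $\mu\neq0$ and $s$, and $a'=\mu'e(s)$. Therefore
\[
\partial_Nw=\mu v,\qquad \partial_{N-1}w=\mu'v,\qquad \partial_Nq_0=\mu,\qquad\partial_{N-1}q_0=\mu' .
\]
The first component of $v$ is $1$, so $\mu$, $v$ and $s$ have order at most $N-3$. It follows that $\bar w=w-q_0v$ has order at most $N-2$.

Now consider \eqref{eq:zeta}. Its right-hand side is a quadratic polynomial in $q_0$ whose coefficients have order at most $N-1$. So it has order at most $N$, and by \eqref{eq:order}, $\tilde\zeta$ has order at most $N-1$. Consequently,
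\[
0=\partial_N\partial_{N-1}\tilde\zeta=\partial_N^2D\tilde\zeta=2\mu^2\big(1+\omega(v,\dot v)\big).
\]
Thus $s$ is a function of the coordinates \eqref{eq:coord} which satisfies the direction equation identically.

We also see that $\zeta=\tilde\zeta+q_0\,\omega(\bar w,v)$ has order at most $N$. Hence all states have order at most $N$, whereas $q^{(l)}$ has order $N+l$ and $\partial_{N+l}q^{(l)}=\mu e$. The chain rule for $\partial_{N+l}$ now yields the following fact. If $\varphi$ has order at most $N$ and involves no derivative of $q$ higher than $q^{(l)}$, where $l\geq1$, then
\begin{equation}\label{eq:star}
\frac{\partial\varphi}{\partial q^{(l)}}\cdot e(s)=0 .
\end{equation}

Let $j$ be the largest integer such that $s$ depends on $q^{(j)}$, and put $j=0$ if $s$ depends on no derivative of $q$. We show that every value of $j$ leads to a contradiction.

\subsection*{The Case $j\geq1$}

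We call a function of $s\in\R^2$ \emph{algebraic} if it is a polynomial in the components of $e(s)$. The following lemma is proven in Appendix \ref{ap}.

\begin{lemma}\label{lem:trans}
Fix $q$ with $q_4\neq0$ and $q_2/q_4$ irrational. Let $\Gamma$ be a non-constant smooth curve in a level set of $g(\cdot,q)$. If $\varphi_0,\varphi_1$ are algebraic and $\varphi_0+s_1\varphi_1$ vanishes on $\Gamma$, then $\varphi_0$ and $\varphi_1$ vanish on $\R^2$.
\end{lemma}

Put $G=g(s,q)$. This function has order at most $N$, and by \eqref{eq:dirg},
\begin{equation}\label{eq:DG}
DG+h(s,u)=0 .
\end{equation}
Differentiating \eqref{eq:DG} with respect to $q^{(j+1)}$ gives $\partial G/\partial q^{(j)}=0$.

Choose a point at which $\partial s/\partial q^{(j)}\neq0$, the ratio $q_2/q_4$ is defined and irrational, and $J(\cdot,q,u)\not\equiv0$. This is possible because, by Lemma \ref{lem:id}(d), the last two conditions hold together on a dense set of pairs $(q,u)$. Starting at this point, vary a suitable component of $q^{(j)}$ in a small interval and keep all other coordinates fixed. Then $s$ traces a curve $\Gamma$ with nonzero velocity. Since $G$ and $q$ stay constant, $\Gamma$ lies in a level set of $g(\cdot,q)$, and Lemma \ref{lem:trans} applies.

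\paragraph{The subcase $j\geq2$.} The row vector $\lambda=\partial G/\partial q^{(j-1)}$ is constant along $\Gamma$. By \eqref{eq:star} with $\varphi=G$ and $l=j-1$, we have $\lambda\cdot e(s)=0$ on $\Gamma$. By Lemma \ref{lem:trans} this holds on $\R^2$, and so $\lambda=0$. As $\partial(DG)/\partial q^{(j)}=\lambda$, equation \eqref{eq:DG} shows that $h(s,u)$ is constant along $\Gamma$. Here $u$ is fixed, because $j\geq2$. So both $g(\cdot,q)$ and $h(\cdot,u)$ are constant on $\Gamma$, and therefore $J(\cdot,q,u)$ vanishes on $\Gamma$. This function is algebraic and not identically zero, which contradicts Lemma \ref{lem:trans}.

\paragraph{The subcase $j=1$.} Now $G$ depends only on $t$ and the state. Since $\Sigma_m$ is control-affine, $DG=\lambda_0+\lambda\cdot u$ with $\lambda_0$ and $\lambda$ independent of $u$. Equation \eqref{eq:DG} becomes
\[
1+\lambda_0+(\lambda+\gamma(s))\cdot u=0 .
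\]
The vector field $e(s)\cdot\partial_u$ annihilates $s$, by \eqref{eq:star} with $l=1$. Applying it to the last equation and using Lemma \ref{lem:id}(d), we obtain
\[
\lambda\cdot e(s)+c_1+c_2+s_1\sigma_1+s_2\sigma_2=0 .
\]
Along $\Gamma$, the vector $\lambda$ is constant and $q_2s_1+q_4s_2$ coincides with an algebraic function. Eliminating $s_2$ gives
\[
\varphi_0+s_1(q_4\sigma_1-q_2\sigma_2)=0\qquad\text{on }\Gamma,
\]
with $\varphi_0$ algebraic. This again contradicts Lemma \ref{lem:trans}.

\subsection*{The Case $j=0$}

Here $s$ is a function of $t$ and the state, and we work on an open subset of the finite-dimensional space with these coordinates. After shrinking it, we may assume for each $a$ that $\sigma_a$ vanishes either nowhere or everywhere. In both cases, $\dd s_a$ is a multiple of $\dd C_a$.

Consider the map $\Phi=(C_1,p_1,C_2,p_2)$ to $\R^4$. On $\R^4$, let
\[
\theta=\sum_{a=1}^2(p_a\dd C_a-C_a\dd p_a),\qquad E=\sum_{a=1}^2(C_a\partial_{C_a}+p_a\partial_{p_a}).
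\]
The form $\dd\theta$ is symplectic, and $E\,\rfloor\,\dd\theta=2\theta$. Put $\beta=\Phi^*\theta$. Writing $\alpha=\omega(w,\dd w)=\sum_i\alpha_i\dd q_i$, the drift and the input vector fields of $\Sigma_m$ are
\[
F=F_0+w\cdot\partial_{\ddot z}+q_0^2\partial_\zeta,\qquad F_0=\partial_t+\dot z\cdot\partial_z+\ddot z\cdot\partial_{\dot z},\qquad Y_i=\partial_{q_i}+\alpha_i\partial_\zeta .
\]
The direction equation holds for an open set of values of $u$. By Lemma \ref{lem:id}(c), it therefore gives
\begin{equation}\label{eq:beta}
\beta(F)=-1,\qquad \beta(Y_i)=0,\quad i=0,\ldots,m-1 .
\end{equation}

\paragraph{The restriction of $\Phi$ to the directions $q$ and $\zeta$.} Let $\mathcal V=\mathrm{span}\{\partial_q,\partial_\zeta\}$. On a leaf of $\mathcal V$, \eqref{eq:beta} implies $\beta=\chi\,(\dd\zeta-\alpha)$ for some function $\chi$. The five-form $\beta\wedge(\dd\beta)^2$ is zero, being a pull-back from $\R^4$. On the leaf it equals
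\[
\chi^3(\dd\zeta-\alpha)\wedge(\dd\alpha)^2=8\chi^3\,\dd\zeta\wedge\dd Q_1\wedge\dd\ell_1\wedge\dd Q_2\wedge\dd\ell_2+(\text{terms without }\dd\zeta).
\]
The displayed product of differentials is nonzero where $q_2q_4\neq0$. Hence $\chi=0$, that is, $\beta$ annihilates $\mathcal V$.

Since $\mathcal V$ is involutive, $\Phi_*\mathcal V$ is isotropic for $\dd\theta$, so its dimension is at most two. On the other hand, the span of the forms $\dd C_a,\dd p_a$ contains the forms $\dd s_a$, and hence the forms $\eta_a=\dd p_a-(\partial_{s_a}p_a)\,\dd s_a$. The forms $\eta_1,\eta_2$ are independent on $\mathcal V$. Therefore $\Phi_*\mathcal V$ is Lagrangian, and
\[
\mathcal K=\mathcal V\cap\ker\Phi_*=\{K\in\mathcal V:\ \eta_1(K)=\eta_2(K)=0\}.
\]
The distribution $\mathcal K$ is involutive, and $s$ is constant on its leaves. So these leaves are open pieces of affine subspaces. In the $q$-coordinates, their direction is $\mathcal N=\ker\eta_1\cap\ker\eta_2\subset\R^m$.

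As $\theta$ vanishes on the Lagrangian subspace $\Phi_*\mathcal V$ and $E\,\rfloor\,\dd\theta=2\theta$, the vector $E$ belongs to this subspace. Choose a smooth vector field $\hat E\in\mathcal V$ with $\Phi_*\hat E=E$. Then
\[
\hat E\,\rfloor\,\dd\beta=2\beta,\qquad K\,\rfloor\,\dd\beta=0\quad\text{for }K\in\mathcal K .
\]

\paragraph{The remaining components of $\beta$.} Put $\pi_0=\beta(F_0)$, and let $\pi=(\pi_q,\pi_P)$ be the row vector with the entries $\beta(\partial_{\ddot z_l})$. Let $Z$ be $F_0$ or one of the $\partial_{\ddot z_l}$. For every vector field $K\in\mathcal V$ we have $[K,Z]\in\mathcal V$, and therefore $K(\beta(Z))=\dd\beta(K,Z)$. Consequently, $\pi_0$ and $\pi$ are constant on the leaves of $\mathcal K$, and
\begin{equation}\label{eq:hom}
\hat E\pi_0=2\pi_0,\qquad \hat E\pi=2\pi .
\end{equation}
The first equation of \eqref{eq:beta} reads
\begin{equation}\label{eq:pi}
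\pi_0+\pi_q\cdot q+\sum_k\pi_{P_k}Q_k(q)=-1 .
\end{equation}
On a leaf of $\mathcal K$, this is a polynomial identity in $q$ with constant coefficients. So its quadratic part vanishes on $\mathcal N$. Evaluating it on $\partial_{q_{k+2}}\in\mathcal N$ gives $\pi_{P_k}=0$ for $k\geq3$. Evaluating it next on $c_1\partial_{q_2}-\sigma_1\partial_{q_1}$ and $c_2\partial_{q_4}-\sigma_2\partial_{q_3}$ gives $\pi_{P_1}=\pi_{P_2}=0$. Then the linear part vanishes on $\mathcal N$ as well, so $\pi_q\cdot\dd q=\lambda_1\eta_1+\lambda_2\eta_2$ for some functions $\lambda_1,\lambda_2$.

In particular, $(\pi_{q_1},\pi_{q_2})=\lambda_1(c_1,\sigma_1)$. If $\lambda_1\neq0$ somewhere, then \eqref{eq:hom} implies $\hat Es_1=0$ there. This is impossible, because $\hat EC_1=C_1\geq1$. So $\lambda_1=0$, and in the same way $\lambda_2=0$. Hence $\pi=0$, and \eqref{eq:pi} gives $\pi_0=-1$. This contradicts \eqref{eq:hom} and completes the proof of Theorem \ref{thm:A}.\hfill$\square$

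\section{Proof of Theorem \ref{thm:B}}\label{se:proofB}

Choose the positive square roots in $e$. Let $\mathcal I$ be the system which consists of \eqref{eq:sys} and the direction equation \eqref{eq:dir}, with $s\in\R^2$ as two additional variables. We show that $\mathcal I$ is generically flat, and that $\Sigma_m\times T$ is generically equivalent to it.

\subsection*{Flatness of $\mathcal I$}

Call $s_1,s_2,\kappa_1,\kappa_2,\rho_1,\rho_2,p_3,\ldots,p_{m-3}$ the base variables. They do not change if a multiple of $e$ is added to $q$. They determine $v$, since $p_a=C_a\kappa_a$. They also determine $\bar q$, through $\bar q_0=0$ and
\begin{equation}\label{eq:qbar}
\begin{aligned}
(\bar q_1,\bar q_2)&=p_1(c_1,\sigma_1)+\rho_1(-\sigma_1,c_1),\\
(\bar q_3,\bar q_4)&=p_2(c_2,\sigma_2)+\rho_2(-\sigma_2,c_2),\qquad \bar q_{k+2}=\frac{p_k+c_1\bar q_1}{e_{k+2}},\quad k\geq3 .
\end{aligned}
\end{equation}
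So replacing $(s,q,\zeta)$ by the base variables, $q_0$ and $\tilde\zeta$ is a global analytic change of coordinates. By Lemma \ref{lem:id}(b), in these coordinates $\mathcal I$ consists of the base equation \eqref{eq:dirk} and
\begin{equation}\label{eq:fibre}
z^{(3)}=\bar w+q_0v,\qquad \dot{\tilde\zeta}=\omega(\bar w,\dot{\bar w})+2q_0\,\omega(v,\dot{\bar w}).
\end{equation}
The base equation can be solved everywhere for $\dot\kappa_1$. Thus the jet manifold of $\mathcal I$ has the global coordinates $t$, $\kappa_1$, $X=(z,\dot z,\ddot z,\tilde\zeta)$, and the remaining base variables and $q_0$ with all their derivatives. A nonzero analytic function of these coordinates is nonzero on an open dense set.

Where $\sigma_1\dot\kappa_1\neq0$, equation \eqref{eq:dirk} can be solved locally for $s_1$. There the base is flat, and the other $m$ base variables form a flat output. The equations \eqref{eq:fibre} have the form required in Lemma \ref{lem:linear}, with $\upsilon=q_0$ and $\nu=6m-8$. The following lemma is proven in Appendix \ref{ap}.

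\begin{lemma}\label{lem:ctrl}
For the system \eqref{eq:fibre}, the determinant $\Delta$ does not vanish identically. This remains true on the trajectories of the base with $\rho_1\equiv0$.
\end{lemma}

Hence $\mathcal I$ is flat on the open dense set where $\sigma_1\dot\kappa_1\Delta\neq0$, with the flat output \eqref{eq:fo}.

\subsection*{Equivalence of $\Sigma_m\times T$ and $\mathcal I$}

Fix $(q,u)$ with $q_2u_4\neq q_4u_2$. The map $s\mapsto(g,h)$ from $\R^2$ to $\R^2$ is the sum of a bounded map and the invertible linear map
\[
s\mapsto(-q_2s_1-q_4s_2,\ u_2s_1+u_4s_2).
\]
It is therefore surjective, by Brouwer's fixed point theorem. By Sard's theorem, its regular values are dense. So at a dense set of points of the jet manifold of $\Sigma_m\times T$, the equations \eqref{eq:solve} have a solution $s$ with $J\neq0$.

Near such a point, the implicit function theorem provides an analytic solution $s=s(q,u,\xi,u_m)$. It satisfies $\dot g=\dot\xi=u_m=-h$, which is the direction equation \eqref{eq:dirg}. This defines a local map from $\Sigma_m\times T$ to $\mathcal I$. Conversely, on $\mathcal I$ put $\xi=g(s,q)$. Then $u_m=\dot\xi=-h(s,u)$, so \eqref{eq:solve} holds. By the uniqueness in the implicit function theorem, the two maps are locally inverse to each other, and so they define an equivalence.

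Since $\mathcal I$ is flat on an open dense set, the same is true for $\Sigma_m\times T$. All maps used are analytic and independent of $t$.\hfill$\square$

\begin{remark}
The system $\Sigma_m$ is also linearizable by a non-endogenous dynamic feedback. Impose $\rho_1=0$ in $\mathcal I$. By Lemma \ref{lem:ctrl}, the resulting system is generically flat, with the other $m$ components of \eqref{eq:fo} as a flat output. Where $(q_1,q_2)\neq0$, the condition $\rho_1=0$ determines $s_1$ locally from $q$. Where $\partial_{s_2}g\neq0$, equation \eqref{eq:dirg} then becomes a scalar compensator $\dot s_2=\varphi(q,u,s_2)$, and $\Sigma_m$ extended by this compensator is flat. So in the real local sense of Definition \ref{def}, the more general question recalled in the introduction cannot have an affirmative answer for $m\geq5$ either.
\end{remark}

\section*{References}

\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
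\item Avanessoff, D., \& Pomet, J.-B. (2007). Flatness and Monge parameterization of two-input systems, control-affine with 4 states or general with 3 states. \emph{ESAIM: Control, Optimisation and Calculus of Variations, 13}, 237--264.
\item Ax, J. (1971). On Schanuel's conjectures. \emph{Annals of Mathematics, 93}, 252--268.
\item Beauville, A., Colliot-Th\'el\`ene, J.-L., Sansuc, J.-J., \& Swinnerton-Dyer, P. (1985). Vari\'et\'es stablement rationnelles non rationnelles. \emph{Annals of Mathematics, 121}, 283--318.
\item Charlet, B., L\'evine, J., \& Marino, R. (1989). On dynamic feedback linearization. \emph{Systems \& Control Letters, 13}, 143--151.
\item Chetverikov, V. N. (2004). Flatness of dynamically linearizable systems. \emph{Differential Equations, 40}, 1747--1756.
\item Fliess, M., L\'evine, J., Martin, P., \& Rouchon, P. (1995). Flatness and defect of non-linear systems: Introductory theory and examples. \emph{International Journal of Control, 61}, 1327--1361.
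\item Fliess, M., L\'evine, J., Martin, P., \& Rouchon, P. (1999a). A Lie--B\"acklund approach to equivalence and flatness of nonlinear systems. \emph{IEEE Transactions on Automatic Control, 44}, 922--937.
\item Fliess, M., L\'evine, J., Martin, P., \& Rouchon, P. (1999b). Some open questions related to flat nonlinear systems. In \emph{Open Problems in Mathematical Systems and Control Theory}. Springer.
\item Gst\"ottner, C., Kolar, B., \& Sch\"oberl, M. (2023). Necessary and sufficient conditions for the linearisability of two-input systems by a two-dimensional endogenous dynamic feedback. \emph{International Journal of Control, 96}. (Preprint 2021.)
\item Hartl, G., Gst\"ottner, C., \& Sch\"oberl, M. (2026). On the linearization of flat multi-input systems via prolongations. arXiv:2602.17562.
\item Hilbert, D. (1912). \"Uber den Begriff der Klasse von Differentialgleichungen. \emph{Mathematische Annalen, 73}, 95--108.
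\item Jakubczyk, B., \& Respondek, W. (1980). On linearization of control systems. \emph{Bulletin de l'Acad\'emie Polonaise des Sciences, S\'erie des Sciences Math\'ematiques, 28}, 517--522.
\item Martin, P., \& Rouchon, P. (1994). Feedback linearization and driftless systems. \emph{Mathematics of Control, Signals, and Systems, 7}, 235--254.
\item Nicolau, F., \& Respondek, W. (2017). Flatness of multi-input control-affine systems linearizable via one-fold prolongation. \emph{SIAM Journal on Control and Optimization, 55}, 3171--3203.
\item Ollivier, F., \& Sadik, B. (2017). Un sous-syst\`eme d'un syst\`eme plat de dimension diff\'erentielle 2 est plat. arXiv:1702.00264.
\item Rouchon, P. (1994). Necessary condition and genericity of dynamic feedback linearization. \emph{Journal of Mathematical Systems, Estimation, and Control, 4}.
\item Silverman, L. M. (1966). Transformation of time-variable systems to canonical (phase-variable) form. \emph{IEEE Transactions on Automatic Control, 11}, 300--303.
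\item Sluis, W. M. (1993). A necessary condition for dynamic feedback linearization. \emph{Systems \& Control Letters, 21}, 277--283.
\end{list}

\appendix
\section{Proofs of Lemmas}\label{ap}

\subsection{Proof of Lemma \ref{lem:linear}}

Put $\Lambda_0=\Lambda$ and $\Lambda_{i+1}=\Lambda_iA+D\Lambda_i$. Then $D(\Lambda_ib_k)=\Lambda_{i+1}b_k-\Lambda_ib_{k+1}$. By induction on $i$, we have $\Lambda_ib_k=0$ for $i+k<\nu-1$ and $\Lambda_ib_k=1$ for $i+k=\nu-1$. In particular, $\Lambda_0,\ldots,\Lambda_{\nu-1}$ are linearly independent. For $y=\Lambda X$ we obtain, up to functions on the jet manifold of the base,
\[
y^{(i)}=\Lambda_iX\quad(i<\nu),\qquad y^{(\nu)}=\Lambda_\nu X+\upsilon .
\]
So, over the base, $(X,\upsilon,\dot\upsilon,\ldots)\mapsto(y,\dot y,\ldots)$ is an invertible change of coordinates.\hfill$\square$

\subsection{Proof of Lemma \ref{lem:id}}

(a) A common zero with $q_0=0$ has $q_1=\ldots=q_4=0$, by $Q_1=Q_2=0$, and is then zero by the remaining equations. A common zero with $q_0=1$ has the form $e(s)$. Every two-dimensional subspace contains a nonzero vector with $q_0=0$.

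(b) Since $Q_k(e)=0$, we have $B_k(\bar q,e)=p_k$ and $Q_k(q)=Q_k(\bar q)+q_0p_k$. So $w=\bar w+q_0v$. By skew-symmetry,
\[
\omega(w,\dot w)=\omega(\bar w,\dot{\bar w})+\dot q_0\,\omega(\bar w,v)+q_0\big(\omega(\bar w,\dot v)+\omega(v,\dot{\bar w})\big)+q_0^2\,\omega(v,\dot v).
\]
Adding $q_0^2$ and subtracting the time derivative of $q_0\,\omega(\bar w,v)$ gives \eqref{eq:zeta}.

(c) The first equality follows from $\ell_a(e)=C_a$. From $p_1=c_1q_1+\sigma_1q_2-q_0$ we get $\dd p_1=\eta_1+(c_1q_2-\sigma_1q_1)\dd s_1$, and therefore
\begin{align*}
p_1\dd c_1-c_1\dd p_1&=(q_0\sigma_1-q_2)\dd s_1-c_1\eta_1\\
&=\dd(-q_2s_1-q_0c_1)+s_1\dd q_2+c_1(\dd q_0-\eta_1).
\end{align*}
Replacing $c_1$ by $C_1$ on the left adds $-2\dd p_1$. The computation for the index $2$ is the same.

(d) The formula for $\gamma\cdot e$ follows from $\eta_a(e)=0$. Differentiation gives $\partial_{s_a}h=2\sigma_a\eta_a(u)$ and
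\begin{equation}\label{eq:gs}
\partial_{s_1}g=-q_2+q_0\sigma_1-2(c_1q_2-\sigma_1q_1),\qquad \partial_{s_2}g=-q_4+q_0\sigma_2-2(c_2q_4-\sigma_2q_3).
\end{equation}
Hence $J=2\sigma_2\eta_2(u)\,\partial_{s_1}g-2\sigma_1\eta_1(u)\,\partial_{s_2}g$. This is not identically zero, because $\eta_1$ and $\eta_2$ are independent.\hfill$\square$

\subsection{Proof of Lemma \ref{lem:trans}}

By \eqref{eq:gs} and $q_2q_4\neq0$, each $\partial_{s_a}g$ is a nonzero trigonometric polynomial in $s_a$ alone. So the critical points of $g(\cdot,q)$ are isolated, and $\Gamma$ contains a non-constant analytic arc $\tau\mapsto s(\tau)$. We regard $s_a$ and $E_a=\exp(\mathrm{i}s_a)$ as germs of functions of $\tau$. Since $g$ is constant on the arc,
\begin{equation}\label{eq:level}
q_2s_1+q_4s_2\in\CC(E_1,E_2).
\end{equation}

Suppose that $n_1s_1+n_2s_2$ is constant for some integers $(n_1,n_2)\neq0$. Then $\CC(E_1,E_2)$ has transcendence degree at most one. As $q_2/q_4$ is irrational, \eqref{eq:level} implies that this field contains both $s_1$ and $s_2$. One of them is non-constant, which contradicts Theorem \ref{thm:ax} with $k=1$.

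So Theorem \ref{thm:ax} applies with $k=2$, and $\CC(s_1,s_2,E_1,E_2)$ has transcendence degree at least three. By \eqref{eq:level}, this field is generated by $s_1,E_1,E_2$. These three germs are therefore algebraically independent.

The restrictions of $\varphi_0$ and $\varphi_1$ to the arc are algebraic over $\CC(E_1,E_2)$, whereas $s_1$ is not. Hence $\varphi_0+s_1\varphi_1=0$ forces both restrictions to be zero.

Finally, let $\varphi$ be an algebraic function which is not identically zero. The analytic functions on $\R^2$ form an integral domain, so $\varphi$ satisfies an equation $\sum_kR_k\varphi^k=0$ on $\R^2$, where the $R_k$ are polynomials in $\exp(\mathrm{i}s_1),\exp(\mathrm{i}s_2)$ and $R_0\neq0$. If $\varphi$ vanished on the arc, we would get $R_0(E_1,E_2)=0$, which is impossible.\hfill$\square$

\subsection{Proof of Lemma \ref{lem:ctrl}}

Along a trajectory of the base, we have
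\[
\exp(-At)\,b_k=(-1)^k\frac{\dd^k}{\dd t^k}\big(\exp(-At)\,b\big).
\]
So, up to a nonzero factor, $\Delta$ is the Wronskian of the components of $\exp(-At)\,b$. For \eqref{eq:fibre}, these components are nonzero constant multiples of
\begin{equation}\label{eq:funs}
t^iv_l\quad(i=0,1,2,\ \text{all }l),\qquad\omega(v,\dot{\bar w}).
\end{equation}
The Wronskian of linearly independent analytic functions is not identically zero. It therefore suffices to find an analytic solution of \eqref{eq:dirk} with $\rho_1\equiv0$ for which the functions \eqref{eq:funs} are linearly independent.

For small $t>0$, take
\[
s_1=t,\qquad s_2=2t,\qquad\kappa_2=\log t,\qquad\rho_1=0,\qquad p_k=\exp(kt)\quad(k\geq3),
\]
and determine $\kappa_1$ from \eqref{eq:dirk}. Since $C_1=C_2=3$ at $t=0$, the function $\kappa_1+\log t$ is holomorphic near $t=0$. The vector $v$ is now fixed, as it does not involve $\rho_2$.

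Consider a linear relation among the components of $v$ with polynomial coefficients. All components other than $p_1=C_1\kappa_1$ and $p_2=C_2\kappa_2$ are holomorphic near $t=0$. Analytic continuation around $t=0$ shows that the coefficients $R_1,R_2$ of $p_1,p_2$ satisfy
\[
R_1\,(2+\cos t)=R_2\,(2+\cos2t),
\]
so they vanish. The coefficient of each $\sqrt{k+\cos^2t}$ vanishes too, because this function has branch points at which all other remaining terms are regular. What is left are the functions $1$, $\cos t$, $\sin t$, $\cos2t$, $\sin2t$ and $\exp(kt)$, which are linearly independent over the polynomials. Hence the functions $t^iv_l$ are linearly independent.

It remains to choose $\rho_2$. We have $\bar q_0=0$ and, by \eqref{eq:qbar}, $\bar q_3=p_2c_2-\rho_2\sigma_2$ and $Q_2(\bar q)=\tfrac12(p_2^2+\rho_2^2)$. Therefore
\[
\omega(v,\dot{\bar w})=-(p_2\sigma_2+C_2\rho_2)\,\dot\rho_2+\psi(t,\rho_2)
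\]
with an analytic function $\psi$. Choose an initial value of $\rho_2$ for which the coefficient of $\dot\rho_2$ is nonzero. By solving a scalar differential equation, we can then make $\omega(v,\dot{\bar w})$ equal to any prescribed analytic function on a small interval. We take one outside the finite-dimensional span of the $t^iv_l$.\hfill$\square$

\end{document}
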